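\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}\newcommand{\fQ}{\mathfrak Q}
\newcommand{\ph}{\varphi}\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}\newcommand{\hc}{\mathrm{h.c.}}
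\newcommand{\sh}{\mathrm{sh}}\newcommand{\pp}{\mathrm p}
\newcommand{\Ko}{\mathcal K_{\mathrm{osc}}}
\allowdisplaybreaks

\title[Bogoliubov dynamics with optimal rate]{Bogoliubov dynamics up to the Gross--Pitaevskii regime: optimal rate, uniformly in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the evolution of $N$ bosons in $\R^3$ with repulsive pair potential $N^{3\beta-1}V(N^\beta x)$, for $0<\beta\le1$. For condensed initial data we prove that Bogoliubov theory, with the potential renormalized by its scattering solution, approximates the many-body wave function in norm with an error $O(N^{-1/2})$. For spatially localized data the estimate is uniform in time. If only the expected number and kinetic energy of the excitations are bounded, the error is $O(N^{-1/6})$. Both exponents are sharp.
\end{abstract}

\maketitle

\section{Introduction}

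This paper concerns the wave function $\Psi_{N,t}=e^{-itH_N}\Psi_{N,0}\in L^2_s(\R^{3N})$ of $N$ bosons with Hamiltonian
\[
H_N=\sum_{j=1}^N-\Delta_{x_j}+\frac1N\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=N^{3\beta}V(N^\beta x).
\]
The parameter $\beta$ interpolates between the mean-field regime $\beta=0$ and the Gross--Pitaevskii regime $\beta=1$.

Bose--Einstein condensation is preserved by this evolution, and for $\beta>0$ the condensate follows a cubic nonlinear Schr\"odinger equation. For $\beta=1$ this was proved in \cite{ESY}, and with the optimal rate at fixed times in \cite{BS,BK}. To approximate $\Psi_{N,t}$ in norm one must also describe the particles outside the condensate. This was done in \cite{GV,LNS} for $\beta=0$ and in \cite{NN} for $\beta<1/2$. For larger $\beta$, short-range correlations become essential; see \cite{BCS,CZ} for Fock space data. Brennecke, Nam, Napi\'orkowski and Schlein \cite{BNNS} treated $N$-particle data for all $0<\beta<1$. Their error in norm is
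\begin{equation}\label{eq:old}
CN^{-\gamma}\exp(C\exp(C|t|)),\qquad \gamma<\tfrac14\min(\beta,1-\beta).
\end{equation}
Caraci, Oldenburg and Schlein \cite{COS} reached $\beta=1$, with error $N^{-1/8}$ and the same dependence on time. The recent paper \cite{CZW} obtains finer estimates on compact time intervals, but for a reference dynamics which is not quadratic. For $\beta=0$ and product data, Nam, Rademacher and Soffer \cite{NRS} proved the rate $N^{-1/2}$ uniformly in time; see \cite{DL} for time-uniform bounds on reduced densities. Our aim is to obtain the rate $N^{-1/2}$, uniformly in time, for every $\beta\in(0,1]$.

Let $\cF$ be the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$ and creation and annihilation operators $a^*_x,a_x$. We write
\[
\cN=d\Gamma(1),\qquad \cK=d\Gamma(-\Delta),\qquad \Ko=d\Gamma(-\Delta+|x|^2),\qquad \one^{\le N}=\one(\cN\le N).
\]
For normalized $\ph\in L^2(\R^3)$, let $\cF_{\perp\ph}$ be the Fock space over $\{\ph\}^\perp$. The excitation map of \cite{LNSS} is the unitary $U_\ph:L^2_s(\R^{3N})\to\one^{\le N}\cF_{\perp\ph}$ with
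\[
U_\ph^*\Phi=\sum_{n=0}^N\frac{a^*(\ph)^{N-n}}{\sqrt{(N-n)!}}\,\Phi^{(n)}.
\]

Let $f_N$ solve $(-\Delta+\frac1{2N}V_N)f_N=0$ with $f_N\to1$ at infinity, so that $0\le f_N\le1$. The effective dynamics is the mean-field Bogoliubov theory of \cite{LNS} for the renormalized potential
\[
W_N=V_Nf_N .
\]
The condensate evolves by
\begin{equation}\label{eq:hartree}
i\partial_t\ph_{N,t}=(-\Delta+W_N*|\ph_{N,t}|^2)\ph_{N,t},\qquad \ph_{N,0}=\ph_0 .
\end{equation}
With $\ph=\ph_{N,t}$, put $Q=1-|\ph\rangle\langle\ph|$, $\Pi(x,y)=\ph(x)\ph(y)$ and $u=W_N*|\ph|^2$. Put also $K_2=(Q\otimes Q)[W_N(x-y)\Pi]$ and $K_1=Q\widetilde K_1Q$, where $\widetilde K_1$ has the kernel $\ph(x)W_N(x-y)\overline{\ph(y)}$. The excitations evolve by
\begin{equation}\label{eq:bog}
i\partial_t\Phi_{N,t}=\bH\,\Phi_{N,t},\qquad
\bH=d\Gamma(-\Delta+u+K_1)+\frac12\int\big(K_2(x,y)a_x^*a_y^*+\hc\big)\,dxdy .
\end{equation}
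This flow maps $\cF_{\perp\ph_0}$ onto $\cF_{\perp\ph_{N,t}}$, because $\bH-d\Gamma(-\Delta+u)$ commutes with $a(\ph)$. We also need the phase
\begin{equation}\label{eq:eta}
\eta_N(t)=-\frac12\int W_N(x-y)\big(1+Nf_N(x-y)\big)|\Pi(x,y)|^2\,dxdy .
\end{equation}

To describe the correlations in the initial state, let $S(k)=\frac12\int(k(x,y)a_x^*a_y^*-\hc)\,dxdy$ for symmetric $k\in L^2(\R^6)$, and define
\begin{equation}\label{eq:k}
T_{N,t}=e^{S(k)},\qquad k=-(Q\otimes Q)\big[Y(x-y)\Pi\big],\qquad Y=(1-2\Delta)^{-1}W_N .
\end{equation}

\medskip
\noindent{\it Hypothesis A:} $0<\beta\le1$; $V\in C_c^\infty(\R^3)$ is radial and non-negative; $\ph_0\in H^4(\R^3)$ and $\|\ph_0\|_2=1$.

\smallskip
\noindent{\it Hypothesis B:} Hypothesis A holds, and $|x|^4\ph_0\in L^2(\R^3)$.

\medskip
Given a normalized $\Phi_{N,0}\in\cF_{\perp\ph_0}$, we set
\[
\Psi_{N,0}=U_{\ph_0}^*\one^{\le N}\Phi_{N,0},\qquad \xi_N=T_{N,0}^*\Phi_{N,0},\qquad
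d_N(t)=\big\|U_{\ph_{N,t}}\Psi_{N,t}-e^{-i\int_0^t\eta_N}\Phi_{N,t}\big\| .
\]

\begin{theorem}\label{thm:1}
Assume Hypothesis A. There is $C>0$ such that, for all $N$ and all $t\in\R$,
\[
d_N(t)\le N^{-\gamma}\exp(C\exp(C|t|)),
\]
where
\begin{itemize}
\item[(i)] $\gamma=1/2$ if $\sup_N\langle\xi_N,(\cK^2+\cN^7)\xi_N\rangle<\infty$;
\item[(ii)] $\gamma=1/6$ if $\sup_N\langle\xi_N,(\cK+\cN)\xi_N\rangle<\infty$;
\item[(iii)] $\gamma=1/6$ if $\Phi_{N,0}=\Omega$, that is, if $\Psi_{N,0}=\ph_0^{\otimes N}$.
\end{itemize}
\end{theorem}

For localized data the dependence on time disappears.

\begin{theorem}\label{thm:2}
Assume Hypothesis B. In each of the cases {\rm(i)--(iii)}, with $\cK$ replaced by $\Ko$,
\[
\sup_{t\in\R}d_N(t)\le CN^{-\gamma}.
\]
\end{theorem}

The exponents in (i) and (ii) cannot be improved, whatever phase is used.

\begin{theorem}\label{thm:3}
Assume Hypothesis A with $V\not\equiv0$. Let $\ph_0$ be a real Schwartz function with $\int\ph_0(\partial_1\ph_0)^3\ne0$, and let $t>0$ be sufficiently small. For each of the cases {\rm(i)} and {\rm(ii)} of Theorem \ref{thm:2} there are admissible initial data and $c>0$ such that, for large $N$,
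\[
\inf_{\theta\in\R}\big\|U_{\ph_{N,t}}\Psi_{N,t}-e^{i\theta}\Phi_{N,t}\big\|\ge cN^{-\gamma}.
\]
\end{theorem}

As a consequence of Theorem \ref{thm:2}, the Gross--Pitaevskii equation is valid for all times, with the rate found in \cite{BS} for fixed times.

\begin{corollary}\label{cor}
Let $\beta=1$, in case {\rm(i)} of Theorem \ref{thm:2}. Let $\phi_t$ solve $i\partial_t\phi_t=-\Delta\phi_t+8\pi\mathfrak a|\phi_t|^2\phi_t$ with $\phi_0=\ph_0$, where $\mathfrak a$ is the scattering length of $V$. Then the one-particle density $\gamma_{N,t}$ of $\Psi_{N,t}$, normalized to have trace one, satisfies
$\sup_t\,(1-\langle\phi_t,\gamma_{N,t}\phi_t\rangle)\le C/N$ for large $N$.
\end{corollary}

{\it Remarks:}
\begin{itemize}
\item[1)] The initial data of \cite[Theorem 1]{BNNS} satisfy (ii); see Lemma \ref{lem:data}. For these data the exponent in \eqref{eq:old}, which is below $1/8$ and vanishes at both ends of the range, is replaced by $1/6$. Our quadratic dynamics differs from the one in \cite{BNNS}. In particular, it involves no auxiliary length scale.
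\item[2)] In (i), the power $7$ can be replaced by any power larger than $6$. The assumption in \cite{COS} is a bound on $\cK^2+\cN^6$, relative to a slightly different correlation transformation.
\item[3)] Whether uncorrelated data admit a norm approximation with an explicit rate at $\beta=1$ was left open in \cite{COS}. Case (iii) provides one. We do not claim that its exponent is optimal, and we do not know whether the spatial weights in Theorem \ref{thm:2} are necessary.
\end{itemize}

\section{Outline of the proof}

We construct a vector which solves the many-body equation up to an error that is small in $L^2$, and conclude by unitarity. No a priori bound on the exact evolution is needed. The excitation map and the Bogoliubov transformation are used as in \cite{LNS,BCS,BNNS}. The cubic unitary of \cite{COS} is replaced by finitely many corrections, built with the resolvent of the excitation Hamiltonian.

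Several ingredients have precedents. Corrections to the Bogoliubov dynamics were constructed for $\beta=0$ in \cite{BPPS}. Writing the interaction as a square is familiar from \cite{FS}, and generating correlations by a resolvent from \cite{BBCO}. The decomposition in Lemma \ref{lem:key} is modelled on the theory of point interactions \cite{DFT}. The compactification of time is a standard tool for the nonlinear Schr\"odinger equation; see \cite{Tao}.

\subsection{Compactification of time}\label{sec:time}
By complex conjugation it suffices to consider $t\ge0$. Since $d_N\le2$, we may assume that $N$ is large. We treat two cases at once.

\smallskip
{\it Case A} (Theorem \ref{thm:1}): $s=t\in[0,t_0]$ and $\mu=1$.

{\it Case B} (Theorem \ref{thm:2}): $s=t/(1+t)\in[0,1)$ and $\mu=1-s$.
\smallskip

In Case B, the unitary $(\Lambda_t\phi)(x)=\mu^{3/2}e^{i\mu|x|^2/4}\phi(\mu x)$ satisfies $\Lambda_t^*(i\partial_t+\Delta)\Lambda_t=\mu^2(i\partial_s+\Delta)$. Applying it to every particle turns the many-body equation, \eqref{eq:hartree} and \eqref{eq:bog} into the same equations in the time $s$, with $V_N/N$, $f_N$, $W_N$ replaced by
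\begin{equation}\label{eq:v}
v(x)=\mu^{-2}N^{-1}V_N(x/\mu),\qquad f(x)=f_N(x/\mu),\qquad W=Nvf .
\end{equation}
The excitation map, the integrated phase and $T_{N,0}$ transform accordingly. The new initial condensate $e^{-i|x|^2/4}\ph_0$ is in $H^4$. The kinetic energy of the new $\xi_N$ is given by $d\Gamma((-i\nabla-x/2)^2)$ in the old one. This operator is bounded by $C\Ko$, and its square by $C\Ko^2$. So it suffices to prove the bounds of Theorem \ref{thm:1} for the potentials \eqref{eq:v}, in Case B with constants independent of $s$.

From now on all objects in \eqref{eq:hartree}--\eqref{eq:k} are built from \eqref{eq:v}. We often drop the indices $N$ and $s$, and a dot denotes $\partial_s$. In both cases
\begin{equation}\label{eq:W}
\omega:=1-f=\frac1{8\pi|\cdot|}*(vf),\qquad \widehat W(q)=\mu\,\widehat w(\mu N^{-\beta}q),\qquad \|W\|_1+\|\dot W\|_1\le C .
\end{equation}
Here $w=Vf_N(N^{-\beta}\cdot)\ge0$ is bounded in $C_c^\infty$, by elliptic regularity.

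\begin{lemma}\label{lem:phi}
There is $C_0$, independent of $t_0$, such that for large $N$
\[
\|\ph_s\|_{H^1}\le C_0,\qquad \|\ph_s\|_{H^4}+\|\dot\ph_s\|_{H^2}+\|\ddot\ph_s\|_2\le C_0e^{C_0s}.
\]
\end{lemma}

In Case B, all constants below are independent of $N$ and $s$. In Case A they may depend on $t_0$. They are polynomial in $C_0e^{C_0t_0}$, except for the series in Lemma \ref{lem:k} and Gr\"onwall's lemma in \eqref{eq:xi}, where such a polynomial is exponentiated once. Hence they are bounded by $\exp(C\exp(Ct_0))$.

\subsection{Fluctuation evolution}
Consider the contraction $\cJ=\cJ^{(N)}=U_\ph^*\one^{\le N}\Gamma(Q)$, defined on all of $\cF$. Put
\[
\hat a_x=a_x-\ph(x)a(\ph),\qquad c^{(N)}_x=\hat a_x+\ph(x)\sqrt{(N-\cN)_+}\,.
\]
The operators $\hat a_x$, $\hat a_x^*$ and $\cN$ commute with $\Gamma(Q)$, and the formula for $U^*_\ph$ gives
\begin{equation}\label{eq:rules}
a_x\cJ^{(N)}=\cJ^{(N-1)}c_x^{(N)},\qquad a_x^*\cJ^{(N-1)}=\cJ^{(N)}(c_x^{(N)})^* .
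\end{equation}
The propagator of $h=-\Delta+u$ transports $\ph$, so $\cJ$ commutes with $i\partial_s-d\Gamma(h)$. For families $X=(X_{xy})$ of operators on $\cF$ and $\cF$-valued functions $g$, we write
\[
X^\dagger g=\int v(x-y)\,X_{xy}^*\,g(x,y)\,dxdy .
\]
Functions of $x-y$, such as $f$ and $\omega$, act on $g$ by multiplication. If $H$ is the $N$-body Hamiltonian with pair potential $v$, then \eqref{eq:rules} yields
\begin{equation}\label{eq:inter}
(H-i\partial_s)\cJ=\cJ(\cL-i\partial_s),\qquad
\cL=d\Gamma(h)+\tfrac12\mathfrak c^\dagger\mathfrak c-\int u(x)(c^{(N)}_x)^*c^{(N)}_x\,dx ,
\end{equation}
where $\mathfrak c_{xy}=c_x^{(N-1)}c_y^{(N)}$. Let $\mathsf r(n)=\sqrt{(N-n)_+(N-1-n)_+}$ and $L_{xy}=\ph(x)\hat a_y+\ph(y)\hat a_x$. Then $\mathfrak c=Nf\Pi+Z$, with
\begin{equation}\label{eq:Z}
Z_{xy}=\hat a_x\hat a_y+N\omega\Pi+\sqrt{(N-1-\cN)_+}\,L_{xy}+(\mathsf r(\cN)-N)\Pi .
\end{equation}
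With $\nu=\langle\ph,u\ph\rangle$, the terms of $\cL$ are computed from
\begin{align*}
(Nf\Pi)^\dagger Z&=\int\overline{K_2}\,a_xa_y+N\!\int W\omega|\Pi|^2+2\sqrt{(N-1-\cN)_+}\,a(Qu\ph)+\nu(\mathsf r(\cN)-N),\\
\int u\,(c^{(N)}_x)^*c_x^{(N)}&=d\Gamma(QuQ)+\nu(N-\cN)_++\big[\sqrt{(N-\cN)_+}\,a(Qu\ph)+\hc\big],\\
\tfrac N2L^\dagger fL&=d\Gamma(QuQ+K_1).
\end{align*}
We obtain the exact identity
\begin{equation}\label{eq:L}
\cL=\eta+\bH+\tfrac12Z^\dagger Z-\tfrac N2L^\dagger fL+\cS,
\end{equation}
where
\[
\cS=\nu\big(\mathsf r(\cN)-(N-\cN)_++\tfrac12\big)+\big[\big(\sqrt{(N-1-\cN)_+}-\sqrt{(N-\cN)_+}\big)a(Qu\ph)+\hc\big].
\]

\subsection{Bogoliubov transformation}
We first fix a way of measuring sizes. Let $\eps=(\mu/N)^{1/2}$ and $\rho=C_V\mu^{-2}N^{3\beta-1}\one(|x|\le C_V\mu N^{-\beta})$, with $C_V$ large. Then
\begin{equation}\label{eq:rho}
v+\mu|\dot v|\le\rho,\qquad \|\rho\|_1\le C\eps^2,\qquad\|\rho\|_{3/2}\le C,\qquad \|\rho\|_\infty\le C\eps^{-4}.
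\end{equation}
Put $\|g\|_\rho^2=\int\rho(x-y)\|g(x,y)\|^2dxdy$, and define $\|g\|_v\le\|g\|_\rho$ in the same way. We regard a family $X$ as an operator from $\cF$ to the space $L^2_\rho$ with norm $\|\cdot\|_\rho$, so that $X^\dagger=X^*(v/\rho)$.

Fix $M\ge1$ and let $\Theta=1+\cN/M$. A vector $\zeta$ in $\cF$ or $L^2_\rho$ is called $O(z)$ if $\|\Theta^m\zeta\|\le C_mz$ for all $m$. We write $O_v(z)$ if this holds for $\|\cdot\|_v$. An operator $X$ is called $O(z)$ if, for some fixed $m_0$, we have $\|\Theta^mX\Theta^{-m-m_0}\|\le C_mz$ for all $m\in\R$. The constants never depend on $M$, or on the parameter $\lambda$ introduced below. Sizes multiply under composition and are preserved by adjoints. If $X=O(z)$ and $g=O_v(z')$, then $X^\dagger g=O(zz')$.

Let $\fQ$ be the space of operators $X=d\Gamma(A)+\int(\kappa_1a^*_xa^*_y+\kappa_2a_xa_y)$ with symmetric kernels $\kappa_j$, normed by $\|X\|_\fQ=\|A\|_{\rm op}+\|\kappa_1\|_2+\|\kappa_2\|_2$. We use the following standard facts; see e.g.\ \cite{GV,LNS}.
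\begin{itemize}
\item We have $X=O(M\|X\|_\fQ)$. Modulo constants, the commutator is a bounded bilinear map on $\fQ$.
\item If $X_s\in\fQ$ is symmetric and continuous in $s$, then $X_s$ and $\cK+X_s$ generate unitary propagators $\cU$. For $s'\le s$, they and their inverses satisfy $\|\Theta^m\cU(s;s')\Theta^{-m}\|\le\exp(C_m\int_{s'}^s\|X\|_\fQ)$. In particular $e^{S(k)}=O(1)$ if $\|k\|_2\le C$.
\end{itemize}

\begin{proposition}\label{prop:gen}
Let $1\le M\le N$, $\cD_{xy}=a_xa_y$ and $\cB=\sqrt N\,T^*LT$. There are a real continuous function $e(s)$ and symmetric operators $\cW_s\in\fQ$ such that
\[
T^*(\bH-i\partial_s)T=e+\cK+\cW-i\partial_s,\qquad \|\cW\|_\fQ\le C,\qquad\|\dot\cW\|_\fQ\le C\mu^{-3/4}.
\]
Moreover, $T^*(\cL-i\partial_s)T=\eta+e+\cG-i\partial_s$, with
\begin{equation}\label{eq:G}
\cG=\cK+\cW+\tfrac12(\cD+\cC)^\dagger(\cD+\cC)-\tfrac12\cB^\dagger f\cB+O(N^{-1/2}M^{3/2}),
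\end{equation}
where $\cC=\cB+\cE$, $\cB=O(M^{1/2})$, $\cE=O(\eps M)$ and $\dot\cC=O(M^{3/2})$.
\end{proposition}

\subsection{Corrected fluctuation evolution}
Call a family $\zeta_s\in\cF$ \emph{regular} if $\zeta_s$, $\dot\zeta_s$ and $\cK\zeta_s$ are continuous in $s$ in each of the norms $\|(\cN+1)^m\cdot\|$. For fixed $N$, the kernel $k$ is $C^1$ in $L^2$ and continuous in $H^2$. Hence $T$ preserves regularity, and the identities above hold on regular families.

\begin{proposition}\label{prop:app}
Let $M,\lambda\ge1$ and suppose that $\alpha:=N^{-1/2}M^{3/2}\lambda^{3/4}\le1$. Let $\xi_0\in\cF$ be normalized, with at most $M$ particles and $\|\cK\xi_0\|\le\lambda M$. Let $i\dot\xi_s=(\cK+\cW_s)\xi_s$. Then there is a regular family $\zeta_s$ such that
\[
\|\zeta_s-\xi_s\|\le C\alpha,\qquad \|(\cG-i\partial_s)\zeta_s\|\le C\mu^{-3/4}\alpha .
\]
\end{proposition}

The mechanism is as follows. The corrections $\zeta-\xi$ cancel the singular term $\cD^\dagger(\cD+\cC)\xi$. In doing so they change $(\cD+\cC)\xi\approx\cB\xi$ into $(\cD+\cC)\zeta\approx f\cB\xi$. The remaining terms in \eqref{eq:G} then cancel as well.

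Section \ref{sec:3} contains the proofs of Lemma \ref{lem:phi} and Proposition \ref{prop:gen}. Proposition \ref{prop:app} is proved in Section \ref{sec:4}, and the theorems in Section \ref{sec:5}.

\section{Analysis of the transformed generator}\label{sec:3}

\begin{proof}[Proof of Lemma \ref{lem:phi}]
For fixed $N$ the kernel $W$ is smooth, so the solution exists in $H^4$ on the whole time interval. The energy $E=\|\nabla\ph\|_2^2+\frac12\int W|\Pi|^2$ satisfies $\dot E=\frac12\int\dot W|\Pi|^2$, which vanishes in Case A. In Case B, \eqref{eq:W} gives $\partial_s\widehat W(q)\le-\widehat w(0)+CN^{-\beta}|q|$, with $\widehat w(0)\ge0$. Therefore
\[
\dot E\le CN^{-\beta}\big\||\ph|^2\big\|_{\dot H^{1/2}}^2\le CN^{-\beta}\big\|\nabla|\ph|^2\big\|_{3/2}^2\le CN^{-\beta}E^2 .
\]
Thus $E$ stays bounded on $[0,1)$ for large $N$. This proves the $H^1$ bound.

For $0\le j\le l\le4$, $l\geq1$, the Gagliardo--Nirenberg inequality gives $\|\nabla^j\ph\|_{p}\le C\|\ph\|_6^{1-j/l}\|\ph\|_{H^l}^{j/l}$ with $\frac1p=\frac16+\frac{j}{3l}$. The Leibniz rule and the inequalities of H\"older and Young then give $\|u\ph\|_{W^{4,6/5}}\le C\|\ph\|_6^2\|\ph\|_{H^4}$. By the endpoint Strichartz estimate \cite{KT}, the Duhamel integral maps $L^2_sL^{6/5}_x$ boundedly to $L^\infty_sL^2_x$. Hence, on an interval $I$ starting at $s_0$,
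\[
\sup_I\|\ph_s\|_{H^4}\le\|\ph_{s_0}\|_{H^4}+C|I|^{1/2}\sup_I\|\ph_s\|_{H^4}.
\]
Iteration over intervals of a fixed small length proves the $H^4$ bound. The bounds on $\dot\ph$ and $\ddot\ph$ follow from the equation and \eqref{eq:W}.
\end{proof}

Define
\[
\sh=\sum_{j\ge0}\frac{(k\bar k)^jk}{(2j+1)!},\qquad \pp=\sum_{j\ge1}\frac{(k\bar k)^j}{(2j)!}-|\ph\rangle\langle\ph| .
\]
Since $T$ commutes with $a(\ph)$, we have
\begin{equation}\label{eq:b}
b_x:=T^*\hat a_xT=a_x+d_x,\qquad d_x=\int\big(\pp(x,y)a_y+\sh(x,y)a_y^*\big)dy .
\end{equation}
For a kernel $A$, put $\|A\|_\sharp=\|A\|_2+\sup_x\|A(x,\cdot)\|_2+\sup_y\|A(\cdot,y)\|_2$ and $\|A\|_\flat=\sup_r\|A(x+r,x)\|_{L^2_x}$.

\begin{lemma}\label{lem:k}
Let $\tilde k=(-\Delta_x-\Delta_y)k+K_2$. The norm $\|k\|_2$ is bounded independently of $N$, $s$ and $t_0$. Furthermore:
\begin{itemize}
\item[(a)] $\|\dot k\|_2+\|\tilde k\|_2+\|\partial_s\tilde k\|_2\le C$ and $\|\ddot k\|_2\le C\mu^{-3/4}$;
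\item[(b)] $\|\pp\|_\sharp+\|\sh\|_\sharp+\|\sh+N\omega\Pi\|_\flat\le C$, and the same holds for the $s$-derivatives of these three kernels;
\item[(c)] $\|\pp\|_{H^1}+\|\sh\|_{H^1}\le CN^{1/2}$, and $k$ is bounded as an operator from $L^2$ to $H^2$, uniformly in $N$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:W}, we have $|\widehat W|+|q||\nabla\widehat W|\le C$, and the same for $\dot W$. Also
\[
|\partial_s^2\widehat W(q)|\le C\mu^{-1}\min(1,\mu|q|)\le C\mu^{-3/4}|q|^{1/4}.
\]
Since $\widehat Y=\widehat W/(1+2q^2)$, the functions $Y$, $\dot Y$, $|x|\nabla Y$ and $|x|\nabla\dot Y$ are bounded in $L^2$. Moreover $\|\ddot Y\|_2\le C\mu^{-3/4}$ and $\|\nabla Y\|_2\le CN^{\beta/2}$. The function $N\omega-Y$ is the convolution of $W$ with the bounded function $(1-e^{-|x|/\sqrt2})/(8\pi|x|)$. So it is bounded in $L^\infty$, together with its $s$-derivative.

Let $k^\circ=-Y(x-y)\Pi$. Then $\|k\|_2\le\|k^\circ\|_2\le\|Y\|_2\|\ph\|_4^2$. The bounds on $\dot k$ and $\ddot k$ follow from Lemma \ref{lem:phi} and $\|Y(x-y)\phi_1(x)\phi_2(y)\|_2\le\|Y\|_2\|\phi_1\|_2\|\phi_2\|_\infty$. Next,
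\[
(-\Delta_x-\Delta_y)k^\circ+W\Pi=Y\Pi+2\nabla Y\cdot(\nabla_x-\nabla_y)\Pi+Y(\Delta_x+\Delta_y)\Pi .
\]
For the middle term we use
\[
\|\nabla\phi_1(\cdot+r)\,\phi_2-\phi_2(\cdot+r)\,\nabla\phi_1\|_2\le C|r|\,\|\phi_1\|_{H^2}\|\phi_2\|_{H^2},
\]
with $\phi_1,\phi_2\in\{\ph,\dot\ph\}$. It follows that the right side and its $s$-derivative are bounded in $L^2$. As $[\Delta,Q]$ and its $s$-derivative are bounded operators, (a) follows.

The norm $\|\cdot\|_\sharp$ is submultiplicative, and $\|A_1A_2\|_\flat\le\|A_1\|_\sharp\|A_2\|_\sharp$. The kernels $k^\circ$ and $|\ph\rangle\langle\ph|$ and their $s$-derivatives are bounded in $\|\cdot\|_\sharp$. The difference $\sh-k^\circ$ is an absolutely convergent sum of products of at least two such kernels or their conjugates. Since $k^\circ+N\omega\Pi=(N\omega-Y)\Pi$, this proves (b).

Finally, (c) follows from $\|k\|_{H^1}\le CN^{\beta/2}$ and from $\|k^\circ\phi\|_{H^2}=\|\ph\,(Y*(\ph\phi))\|_{H^2}\le C\|\phi\|_2$.
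\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gen}]
Write $S=S(k)$ and $\cP(\kappa)=\frac12\int(\kappa\,a^*_xa^*_y+\hc)$. Then $[\cK,S]=\cP(\tilde k)-\cP(K_2)$. An integration by parts in $\theta$ gives
\[
T^*(\cK+\cP(K_2))T=\cK+\int_0^1e^{-\theta S}\big(\cP(\tilde k)+\theta[\cP(K_2),S]\big)e^{\theta S}d\theta .
\]
Up to a constant, $[\cP(K_2),S]=d\Gamma(K_2\bar k+k\overline{K_2})$. Thus, modulo constants,
\[
\cW=T^*d\Gamma(u+K_1)T+\int_0^1e^{-\theta S}\big(\cP(\tilde k)+\theta\,d\Gamma(K_2\bar k+k\overline{K_2})-iS(\dot k)\big)e^{\theta S}d\theta .
\]
The operator norms of $u$, $K_1$, $K_2$ and of their $s$-derivatives are bounded, by \eqref{eq:W} and Lemma \ref{lem:phi}. Conjugation with $e^{\theta S}$ acts on $\fQ$ as $\exp(-\theta\,\mathrm{ad}_S)$. So Lemma \ref{lem:k}(a) implies the bounds on $\cW$ and $\dot\cW$.

We now conjugate \eqref{eq:L}. Distinguishing $n\le N/2$ from $n>N/2$, we find
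\[
|\mathsf r(n)-(N-n)_++\tfrac12|\le C\frac{n+1}N,\qquad
\big|\sqrt{(N-1-n)_+}-\sqrt{(N-n)_+}\big|\le C\frac{n+1}{\sqrt N}.
\]
Hence $T^*\cS T=O(N^{-1/2}M^{3/2})$. Integrating first at fixed $x-y$ and using $\|\rho\|_1\le C\eps^2$, we see that $L$ and $\dot L$ are $O(\eps M^{1/2})$, and that $\Pi$ and $\dot\Pi$ are $O(\eps)$. In particular $\cB=O(M^{1/2})$. By \eqref{eq:Z} and \eqref{eq:b}, $T^*ZT=\cD+\cB+\cE$ with
\begin{align*}
\cE_{xy}={}&d_xa_y+d_ya_x+d_xd_y+(\sh+N\omega\Pi)(x,y)\\
&+T^*\Big[\big(\sqrt{(N-1-\cN)_+}-\sqrt N\big)L_{xy}+(\mathsf r(\cN)-N)\Pi\Big]T .
\end{align*}
By Lemma \ref{lem:k}(b), $d_x=O(M^{1/2})$ uniformly in $x$, and $\int\|d_x\xi\|^2dx\le C\|(\cN+1)^{1/2}\xi\|^2$. The same holds for $\dot d_x$. Therefore the first line and its $s$-derivative are $O(\eps M)$. The second line is $O(\eps M)$ because
\[
\big|\sqrt{(N-1-n)_+}-\sqrt N\big|\le(n+1)/\sqrt N,\qquad |\mathsf r(n)-N|\le n+1 .
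\]
Since $\dot T=O(M)$, differentiating $\cB$ or the second line costs at most a factor $M$. As $\eps M\le M^{1/2}$, we obtain $\dot\cC=O(M^{3/2})$.
\end{proof}

\section{Construction of the corrected dynamics}\label{sec:4}

Throughout this section $M$, $\lambda$ and $\alpha$ are as in Proposition \ref{prop:app}. We put
\[
\cA=\cK+\lambda(\cN+1),\qquad G=\big(\cA+\tfrac12\cD^\dagger\cD\big)^{-1},\qquad \delta=\eps\lambda^{-1/4}.
\]
Note that $\frac12\cD^\dagger\cD$ is the second quantization of $v(x-y)$, so $G$ commutes with $\cN$.

For a function $F(x_1,x_2,\dots)$, let $F_r$ be its restriction to $x_1-x_2=r$. We view it as a function of $X=(x_1+x_2)/2$ and of the other variables. Fourier inversion in $r$ gives
\begin{equation}\label{eq:trace}
\sup_r\|F_r\|\le C\Big\|\int|\widehat F(P-q,q,\dots)|\,dq\Big\|_{L^2(dP\,\dots)} .
\end{equation}

\begin{lemma}\label{lem:res}
We have
\[
\cD=O(\eps^{-2}M),\qquad \cD\cA^{-1}=O(\delta),\qquad \cD G=O(\delta),\qquad \cD G\cD^*=O(M).
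\]
With respect to $\|\cdot\|_v$, we have $0\le\frac12\cD G\cD^\dagger\le1$.
\end{lemma}

\begin{proof}
For $F$ in the $n$-particle sector, $\|\cD F\|_\rho^2=n(n-1)\int\rho(r)\|F_r\|^2dr$. So the first bound follows from \eqref{eq:rho}. Next,
\[
\int\frac{dq}{(\lambda+q^2)(\lambda+(P-q)^2)}\le C\lambda^{-1/2}.
\]
Hence \eqref{eq:trace} and the Cauchy--Schwarz inequality give
\[
\|\cD F\|_\rho^2\le C\eps^2\lambda^{-1/2}\sum_{i\ne j}\langle F,(\lambda-\Delta_i)(\lambda-\Delta_j)F\rangle\le C\delta^2\|\cA F\|^2 .
\]
Since $v\ge0$, the Trotter formula implies $|GF|\le\cA^{-1}|F|$ pointwise. This proves the third bound. Sobolev's inequality and \eqref{eq:rho} give $\cD^*\cD\le C\cN\cK\le C\cN G^{-1}$, and the fourth bound follows. The last claim is a consequence of $\frac12\cD^\dagger\cD\le G^{-1}$.
\end{proof}

The next lemma shows that $G$ reproduces the two-body scattering solution. For an $n$-particle function with $n\ge2$, let $\mathsf m$ denote multiplication by $\min(|q_1|,|q_2|)$ in Fourier space. For $n<2$, set $\mathsf m=0$.

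\begin{lemma}\label{lem:key}
Let $\psi$ be a function on $\R^3$ with values in the $n$-particle sector, and let $g(x,y)=\ph(x)\psi(y)+\ph(y)\psi(x)$. Then
\[
\big\|\tfrac12\cD G\cD^\dagger g-\omega g\big\|_v\le C\eps^3\big(\|\nabla_x\psi\|+(n+1)^{1/2}\|\cA^{1/2}\psi\|+n^2\|\mathsf m\psi\|\big),
\]
where the norms on the right are taken in $L^2(dx)$.
\end{lemma}

\begin{proof}
Let $\zeta=\frac12\cA^{-1}\cD^\dagger fg$ and $g'=\cD\zeta-\omega g$. Then $G^{-1}\zeta=\frac12\cD^\dagger(g+g')$, and so
\[
\tfrac12\cD G\cD^\dagger g-\omega g=\big(1-\tfrac12\cD G\cD^\dagger\big)g' .
\]
By Lemma \ref{lem:res} and $\|v\|_1\le C\eps^2$, it suffices to bound $\sup_r\|g'_r\|$ by $C\eps^2$ times the bracket in the statement. As a function of $n+2$ variables,
\[
\cD\zeta=\sum_{i<j}\cA^{-1}F^{ij},\qquad F^{ij}=(vf)(x_i-x_j)\,g(x_i,x_j;\text{other variables}).
\]

{\it The pair $(1,2)$.} Write $\cA=-2\Delta_r+2\varkappa^2$, where $2\varkappa^2=-\frac12\Delta_X+\cK+\lambda(n+3)$ and $\cK$ acts on the other $n$ variables. By \eqref{eq:W},
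\[
(\cA^{-1}F^{12})_r-\omega(r)g_r=\int\frac{(vf)(r')}{8\pi|r-r'|}\big(e^{-\varkappa|r-r'|}g_{r'}-g_r\big)dr' .
\]
Since $\ph\in W^{1,\infty}$, the norm of this expression is at most
\[
C\|v\|_1\sup_{r'}\big(\|\varkappa g_{r'}\|+\|\nabla_{r'}g_{r'}\|\big)\le C\eps^2\big(\|\nabla_x\psi\|+\|\cA^{1/2}\psi\|\big).
\]

For the other pairs we use $|\widehat{F^{ij}}|\le C\phi(q_i+q_j;\text{other momenta})$, where $\phi=\int v(r)|\widehat{g_r}|\,dr$. We also use the inequality
\begin{equation}\label{eq:schur}
\Big\|\int\frac{\phi_0(q)}{q^2+p^2}\,dq\Big\|_{L^2(dp)}\le C\big\||q|\phi_0\big\|_2 \qquad\text{on }\R^3 .
\end{equation}
It follows from Schur's test for the kernel $|q|^{-1}(q^2+p^2)^{-1}$, with the weight $|q|^{-3/2}$.

{\it Pairs with one index in $\{1,2\}$.} There are $2n$ of them. By symmetry we consider $(1,3)$. In view of \eqref{eq:trace}, we have to estimate the $L^2$ norm of
\[
\int\frac{\phi(P+q_3-q_2;q_2,q_4,\dots)}{q_2^2+q_3^2}\,dq_2 .
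\]
We apply \eqref{eq:schur} with $p=q_3$, at fixed $P+q_3$. By Minkowski's inequality and the symmetry of $\psi$, the result is at most $C\eps^2n^{-1/2}\|\cK^{1/2}\psi\|$.

{\it Pairs disjoint from $\{1,2\}$.} There are fewer than $n^2$ of them. For $(3,4)$ we have to estimate
\[
\int\frac{\phi(q_3+q_4;q_1,q_2,q_5,\dots)}{q_1^2+q_2^2+q_3^2}\,dq_2,\qquad q_1=P-q_2 .
\]
Split the integral according to whether $|q_1|$ or $|q_2|$ is smaller. On each part, apply \eqref{eq:schur} with $q$ the smaller momentum and $p=q_3$, at fixed $P$ and $q_3+q_4$. The result is at most $C\eps^2\|\mathsf m\psi\|$.

Summing over all pairs proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:app}]
We will often use the following consequences of $\alpha\le1$:
\begin{equation}\label{eq:par}
\delta\lambda M^{3/2}=\mu^{1/2}\alpha,\qquad \eps M^{3/2}\le\alpha,\qquad \delta M^{1/2}\le\eps^{2/3},\qquad \lambda M^3\le N .
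\end{equation}

\medskip\noindent{\it Step 1: averaging in time.}
Extend $\xi_s$ to $s\in[-1,0]$ by setting $\cW_s=\cW_0$ and $\mu=1$ there. Let $\cU$ be the propagator of $\cK+\cW$. Differentiating the equation, which is justified by difference quotients, gives
\[
\dot\xi_s=\cU(s;0)\dot\xi_0-i\int_0^s\cU(s;s')\,\dot\cW_{s'}\xi_{s'}\,ds' .
\]
Since $\|\dot\cW\|_\fQ$ is integrable and $\cK\xi=i\dot\xi-\cW\xi$, the family $\xi_s$ is regular and
\begin{equation}\label{eq:xi}
\cU=O(1),\qquad\xi=O(1),\qquad \dot\xi=O(\lambda M),\qquad \cA\xi=O(\lambda M).
\end{equation}
We have no bound on $\cA\dot\xi$. We therefore replace $\xi$ by
\[
\bar\xi_s=\frac1\tau\int_{s-\tau}^s\xi_{s'}\,ds',\qquad \tau=N^{-1/2}\lambda^{-1/4}\ge\delta .
\]
This vector obeys the bounds \eqref{eq:xi}. In addition, $\bar\xi-\xi=O(\tau\lambda M)=O(\alpha)$ and $\cA\partial_s\bar\xi=O(\lambda M/\tau)$. By Lemma \ref{lem:res},
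\begin{equation}\label{eq:Dxi}
\cD\bar\xi=O(\delta\lambda M)=O(\alpha M^{-1/2}),\qquad \cD\partial_s\bar\xi=O(\lambda M).
\end{equation}
Since $\mu$ is non-increasing,
\begin{equation}\label{eq:r1}
(\cK+\cW_s-i\partial_s)\bar\xi_s=\frac1\tau\int_{s-\tau}^s(\cW_s-\cW_{s'})\xi_{s'}\,ds'=O(\mu^{-3/4}\tau M)=O(\mu^{-3/4}\alpha).
\end{equation}

\medskip\noindent{\it Step 2: the corrections.}
Define recursively
\[
g_1=(\cD+\cC)\bar\xi,\qquad \chi_j=-\tfrac12G\cD^\dagger g_j,\qquad g_{j+1}=\cC\chi_j\qquad(1\le j\le5).
\]
Put $\chi=\sum_{j=1}^5\chi_j$ and $\zeta=\bar\xi+\chi$. This family is regular, because $v$ is bounded for fixed $N$ and $s$. Since $\cC=O(M^{1/2})$ and $G\cD^\dagger=O(\delta)$, we find
\begin{equation}\label{eq:chi}
g_j=O\big(M^{1/2}(\delta M^{1/2})^{j-1}\big),\qquad \chi_j=O\big((\delta M^{1/2})^j\big).
\end{equation}
In particular $\zeta-\xi=O(\alpha)$. Adding the equations $G^{-1}\chi_j=-\frac12\cD^\dagger g_j$ gives
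\[
\cK\chi+\tfrac12\cD^\dagger(\cD+\cC)\zeta=\tfrac12\cD^\dagger g_6-\lambda(\cN+1)\chi .
\]
Inserting this in \eqref{eq:G} and using \eqref{eq:r1}, we arrive at
\begin{equation}\label{eq:res}
\begin{split}
(\cG-i\partial_s)\zeta={}&\big(\cW-\lambda(\cN+1)\big)\chi+\tfrac12\cD^\dagger g_6-i\dot\chi\\
&+\tfrac12\big[\cC^\dagger(\cD+\cC)\zeta-\cB^\dagger f\cB\zeta\big]+O(\mu^{-3/4}\alpha).
\end{split}
\end{equation}
The first term on the right is $O(\lambda M\cdot\delta M^{1/2})=O(\alpha)$. By Lemma \ref{lem:res}, \eqref{eq:par} and \eqref{eq:chi}, the second is $O(\eps^{-2}M^{3/2}\eps^{10/3})=O(\alpha)$.

\medskip\noindent{\it Step 3: the time derivative.}
Differentiating $G^{-1}\chi_j=-\frac12\cD^\dagger g_j$, we obtain
\[
\dot\chi_j=-\tfrac12G\cD^*(\dot v/\rho)(g_j+\cD\chi_j)-\tfrac12G\cD^\dagger\dot g_j .
\]
Here $g_j=O(M^{1/2})$, and so $\cD\chi_j=O(M^{3/2})$ by Lemma \ref{lem:res}. Thus the first term is $O(\mu^{-1}\delta M^{3/2})$. By \eqref{eq:xi}, \eqref{eq:Dxi} and Proposition \ref{prop:gen}, we have $\dot g_1=O(\lambda M^{3/2})$. Moreover $\dot g_{j+1}=\dot\cC\chi_j+\cC\dot\chi_j$. Since $\delta M^{1/2}\le1$, induction on $j$ gives
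\[
\dot g_j=O(\mu^{-1}\lambda M^{3/2}),\qquad \dot\chi_j=O(\mu^{-1}\delta\lambda M^{3/2})=O(\mu^{-1/2}\alpha).
\]

\medskip\noindent{\it Step 4: the cancellation.}
We have $\cB\bar\xi=\sqrt N(\ph(x)\psi(y)+\ph(y)\psi(x))$ with $\psi(x)=b_x\bar\xi$. By \eqref{eq:xi}, $\cA^{1/2}\bar\xi=O((\lambda M)^{1/2})$. With \eqref{eq:b} and Lemma \ref{lem:k}(c), it follows that
\[
\nabla_x\psi,\ \cA^{1/2}\psi=O\big(M^{1/2}(N^{1/2}+(\lambda M)^{1/2})\big)=O(M^{1/2}N^{1/2}).
\]
For $\mathsf m\psi$ we need no derivative of $\sh$. Indeed, the $n$-particle component of $\int\sh(x,y)a^*_y\bar\xi\,dy$ is $n^{-1/2}\sum_j\sh(x,x_j)\,\bar\xi^{(n-1)}$, where $\bar\xi^{(n-1)}$ depends on the variables other than $x_j$. In each summand we bound $\mathsf m$ by the momentum of a variable of $\bar\xi^{(n-1)}$. By symmetry, the total is at most $C\|\cK^{1/2}\bar\xi^{(n-1)}\|$. The annihilation part of $b_x$ similarly contributes at most $C\|\cK^{1/2}\bar\xi^{(n+1)}\|$. Hence $\mathsf m\psi=O((\lambda M)^{1/2})$.

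We apply Lemma \ref{lem:key} in each sector. Since $M^2(\lambda M)^{1/2}\le MN^{1/2}$ by \eqref{eq:par}, we obtain
\begin{equation}\label{eq:keyuse}
\big(1-\tfrac12\cD G\cD^\dagger\big)\cB\bar\xi=f\cB\bar\xi+O_v(\eps^3NM)=f\cB\bar\xi+O_v(\alpha M^{-1/2}).
\end{equation}
By \eqref{eq:Dxi} and \eqref{eq:chi}, the vectors $g_1-\cB\bar\xi$ and $g_2,\dots,g_6$ are $O(\alpha M^{-1/2})$. Using \eqref{eq:keyuse} and the last claim of Lemma \ref{lem:res}, we conclude that
\[
(\cD+\cC)\zeta=\big(1-\tfrac12\cD G\cD^\dagger\big)\sum_{j=1}^5g_j+g_6=f\cB\bar\xi+O_v(\alpha M^{-1/2}).
\]
The square bracket in \eqref{eq:res} therefore equals $\cE^\dagger f\cB\bar\xi-\cB^\dagger f\cB\chi+O(\alpha)$. Both explicit terms are $O(\eps M^{3/2})=O(\alpha)$. This completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:5}

Let $\cU_N(s)$ and $\cU_2(s)$ be the propagators of $H$ and $\bH$, starting at time $0$. Put
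\[
\cR_s=\cU_N(s)\cJ_0-e^{-i\int_0^s\eta}\cJ_s\,\cU_2(s),\qquad\text{so that }\|\cR_s\|\le2 .
\]
Let $\xi_0$ be as in Proposition \ref{prop:app}. By \eqref{eq:inter} and Proposition \ref{prop:gen}, the vector $e^{-i\int_0^s(\eta+e)}\cJ_sT_s\zeta_s$ solves the many-body equation up to an error of norm at most $C\mu^{-3/4}\alpha$. This is integrable in $s$. Moreover $\cU_2(s)T_0\xi_0=e^{-i\int_0^se}\,T_s\xi_s$. So Duhamel's formula gives $\|\cR_sT_0\xi_0\|\le C\alpha$. This bound holds trivially if $\alpha>1$.

Choose $\lambda=\|(\cK+M)\xi_0\|/M$. By homogeneity, every $\xi\in\cF$ with at most $M$ particles satisfies
\begin{equation}\label{eq:main}
\|\cR_sT_0\xi\|\le CN^{-1/2}M^{3/4}\|\xi\|^{1/4}\|(\cK+M)\xi\|^{3/4}.
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
In all three cases $\langle\xi_N,\cN\xi_N\rangle\le C$. The bounds on the propagators then give
\begin{equation}\label{eq:NPhi}
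\langle\Phi_{N,t},\cN\Phi_{N,t}\rangle\le C .
\end{equation}
Hence $\|(1-\one^{\le N})\Phi_{N,t}\|\le CN^{-1/2}$. By Section \ref{sec:time}, it remains to estimate $\|\cR_sT_0\xi_N\|$ in Cases A and B.

(i) Apply \eqref{eq:main} to $\one(M/2<\cN+1\le M)\xi$, for $M=1,2,4,\dots$. Since $\sum_MM^{3/4-7/8}<\infty$, we get
\begin{equation}\label{eq:main2}
\|\cR_sT_0\xi\|\le CN^{-1/2}\|(\cN+1)^{7/2}\xi\|^{1/4}\|(\cK+\cN+1)\xi\|^{3/4}.
\end{equation}

(ii) The vector $\one(M/2<\cK+\cN+1\le M)\xi_N$ has norm at most $CM^{-1/2}$. By \eqref{eq:main} and $\|\cR_s\|\le2$,
\[
\|\cR_sT_0\xi_N\|\le C\sum_{M\text{ dyadic}}\min(1,N^{-1/2}M^{3/2})\,M^{-1/2}\le CN^{-1/6}.
\]

(iii) Here $\xi_N=e^{-S(k)}\Omega$. Define $k_j$ like $k$ at time $0$, but with $\widehat Y$ restricted to $|q|\le2^j$. Since $|\widehat Y|\le C/(1+q^2)$, we have $\|k-k_j\|_2\le C2^{-j/2}$ and $\|k_j\|_{H^2}\le C2^{3j/2}$. Put $\xi^j=e^{-S(k_j)}\Omega$. Differentiating along the segment from $k_j$ to $k$, and using $\|[\cK,S(k_j)]\|_\fQ\le C\|k_j\|_{H^2}$, we find
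\[
\|(\cN+1)^{7/2}(\xi_N-\xi^j)\|\le C2^{-j/2},\qquad \|(\cK+\cN+1)\xi^j\|\le C2^{3j/2}.
\]
By \eqref{eq:main2}, $\|\cR_sT_0\xi^0\|\le CN^{-1/2}$ and $\|\cR_sT_0(\xi^{j+1}-\xi^j)\|\le CN^{-1/2}2^j$. Summing over $j<J$ gives $\|\cR_sT_0\xi_N\|\le C(N^{-1/2}2^J+2^{-J/2})$. We choose $2^J$ of order $N^{1/3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{thm:2} and \eqref{eq:NPhi} give $\|(\cN/N)^{1/2}U_{\ph_{N,t}}\Psi_{N,t}\|\le CN^{-1/2}$. This is the claim with $\ph_{N,t}$ in place of $\phi_t$. It remains to compare these two functions, which we do in the variables of Case B.

There $\phi$ solves the Hartree equation with $W$ replaced by $8\pi\mathfrak a\mu\,\delta_0$, and the proof of Lemma \ref{lem:phi} bounds it in $H^4$. Since $\int w=8\pi\mathfrak a$, we have $|\widehat W(q)-8\pi\mathfrak a\mu|\le C|q|/N$. Hence $\partial_s\|\ph-\phi\|_2\le C\|\ph-\phi\|_2+C/N$ on $[0,1)$. It follows that $\sup_t\|\ph_{N,t}-\phi_t\|_2\le C/N$.
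\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
The idea is to compare two exact solutions which differ by a small translation. We work in Case A, with $t\le1$. Put $g_t=\partial_1\ph_t$ and $m_3(t)=\langle g_t,-i\partial_1g_t\rangle$. Since $\ph_0$ is real and momentum is conserved, we have $m_3(0)=0$ and $g_t\perp\ph_t$.

\medskip\noindent{\it Step 1: $m_3$ is not conserved.}
The Hartree equation gives $\dot m_3=2\operatorname{Re}\langle\partial_1^2\ph,\partial_1(u\ph)\rangle$. Thus $|\ddot m_3|\le C$ and, as $N\to\infty$,
\[
\dot m_3(0)=-6\int w\cdot\int\ph_0(\partial_1\ph_0)^3+o(1).
\]
By the maximum principle, $f_N(N^{-\beta}\cdot)$ is bounded below by the scattering solution of $V$. So $\int w\ge c>0$. For small fixed $t>0$ and large $N$, it follows that $c\le|m_3(t)|\le1$.

\medskip\noindent{\it Step 2: translations.}
Let $\mathsf W(g)=\exp(a^*(g)-a(g))$. Differentiating the Hartree equation in $x_1$ gives $i\dot g=hg+(\partial_1u)\ph$. The last term is orthogonal to $\ph$, because $W$ is even. It therefore equals $K_1g+K_2\bar g$, and consequently
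\begin{equation}\label{eq:weyl}
\cU_2(t)\mathsf W(zg_0)=\mathsf W(zg_t)\cU_2(t)\qquad(z\in\R).
\end{equation}
Let $\Phi_t=\cU_2(t)T_0\Omega$ and $A=Q\partial_1Q$. The commutator $[d\Gamma(\partial_1),S(k)]$ is bounded in $\fQ$, since translating both variables of $k$ does not differentiate $Y$. Also $A-\partial_1$ is a bounded operator. So \eqref{eq:xi}, with $M=\lambda=1$, gives
\[
\|d\Gamma(A)\Phi_t\|+\|(\cN+1)^{3/2}\Phi_t\|\le C .
\]
Let $\mathsf P=d\Gamma(\partial_1)$ on $L^2_s(\R^{3N})$. By \eqref{eq:rules},
\[
\mathsf P\cJ=\cJ\big(d\Gamma(A)+a^*(g)\sqrt{(N-\cN)_+}-\sqrt{(N-\cN)_+}\,a(g)\big).
\]
Let $1\le n\le N^{1/3}$ and $0\le b\le b_n=\sqrt{n/N}$, and set $\Phi(b)=e^{iNb^3m_3/3}\,\mathsf W(\sqrt Nbg)\Phi_t$. Conjugation with this Weyl operator turns $d\Gamma(A)$ into
\[
d\Gamma(A)+\sqrt Nb\,\big(a^*(Ag)-a(Ag)\big)+iNb^2m_3 .
\]
The last term matches the derivative of the phase in $\Phi(b)$. Using $|\sqrt{(N-\cN)_+}-\sqrt N|\le\cN/\sqrt N$, we obtain
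\[
\|(\partial_b-\mathsf P)\cJ\Phi(b)\|\le C(\sqrt n+N^{-1/2}n^{3/2})\le C\sqrt n .
\]
Put $\mathsf W_t=\mathsf W(\sqrt ng_t)$ and $\vartheta_t=\frac13n^{3/2}N^{-1/2}m_3(t)$. Integration over $b$ gives
\begin{equation}\label{eq:transl}
\big\|e^{b_n\mathsf P}\cJ_t\Phi_t-e^{i\vartheta_t}\cJ_t\mathsf W_t\Phi_t\big\|\le CnN^{-1/2}.
\end{equation}
The translation $e^{b_n\mathsf P}$ commutes with $H_N$. We use \eqref{eq:transl} at the times $0$ and $t$, and Theorem \ref{thm:1}(i) for $\xi_N=\Omega$. Since $\vartheta_0=0$, and since $\|(1-\one^{\le N})\mathsf W_t\Phi_t\|^2\le Cn/N$, we find
\begin{equation}\label{eq:wrong}
\big\|U_{\ph_t}e^{-itH_N}\cJ_0\mathsf W_0\Phi_0-e^{-i\int_0^t\eta}e^{i\vartheta_t}\mathsf W_t\Phi_t\big\|\le CnN^{-1/2}.
\end{equation}
By \eqref{eq:weyl}, the Bogoliubov dynamics misses the phase $\vartheta_t$.

\medskip\noindent{\it Step 3: the initial data.}
Take $\Phi_{N,0}$ proportional to $\Phi_0+n^{-1/2}\mathsf W_0\Phi_0$. Then $\xi_N$ is proportional to $\Omega+n^{-1/2}\mathsf W(\sqrt ng')\Omega$, where $\mathsf W(g')=T_0^*\mathsf W(g_0)T_0$. The norm of this vector lies in $[1,2]$. We have $\|g'\|_2\ge c$, and $g'-g_0=k\phi$ with $\|\phi\|_2\le C$. By Lemma \ref{lem:k}(c) and the decay of $\ph_0$, it follows that $\|(-\Delta+|x|^2)g'\|_2\le C$. So assumption (ii) of Theorem \ref{thm:2} holds uniformly in $n$, and assumption (i) holds for fixed $n$.

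For $n$ large, $\langle\Phi_t,\mathsf W_t\Phi_t\rangle=e^{-n\|g'\|^2/2}\le\frac12$. Since $|\vartheta_t|\le1$, we have for every $\theta$
\[
\big\|(1-e^{i\theta})\Phi_t+n^{-1/2}(e^{i\vartheta_t}-e^{i\theta})\mathsf W_t\Phi_t\big\|\ge cn^{-1/2}|e^{i\vartheta_t}-1|\ge cnN^{-1/2}.
\]
By \eqref{eq:wrong} and Theorem \ref{thm:1}(i), the infimum in the theorem is at least $(cn-C\sqrt n)N^{-1/2}$. A large fixed $n$ gives the claim for (i), and $n=N^{1/3}$ gives the claim for (ii).
\end{proof}

We finish with the comparison announced in Remark 1. The initial data of \cite{BNNS} correspond to $\Phi_{N,0}=e^{S(k')}\xi'$, with $\langle\xi',(\cK+\cN)\xi'\rangle\le C$ and
\[
k'=-(Q\otimes Q)\big[N\omega'(x-y)\,\ph_0^2((x+y)/2)\big].
\]
Here $\beta<1$, and $f'=1-\omega'$ is the Neumann ground state of $-\Delta+\frac1{2N}V_N$ on a fixed ball $|x|\le\ell$, normalized and extended by $f'=1$ for $|x|\ge\ell$. Let $\lambda_N$ be its eigenvalue. By \cite[Lemma 2.1]{BCS}, we have $0\le N\lambda_N\le C$, $0\le N\omega'\le C/|x|$ and $N|\nabla\omega'|\le C/|x|^2$.

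\begin{lemma}\label{lem:data}
The vector $\xi_N=T_{N,0}^*e^{S(k')}\xi'$ satisfies $\langle\xi_N,(\cK+\cN)\xi_N\rangle\le C\langle\xi',(\cK+\cN+1)\xi'\rangle$. Under Hypothesis B the same holds with $\Ko$ in place of $\cK$.
\end{lemma}

\begin{proof}
The function $z=N(\omega'-\omega)$ solves $(-2\Delta+v)z=-2N\lambda_Nf'\one(|x|\le\ell)$. Testing with $z$ and using Sobolev's inequality gives $\|\nabla z\|_2\le C$. In Fourier space one sees that $\|\nabla(N\omega-Y)\|_2\le C$. So $N\omega'-Y$ is bounded in $H^1$. The kernel $N\omega'(x-y)[\ph_0^2((x+y)/2)-\Pi]$ is also bounded in $H^1$, because the bracket vanishes at $x=y$. Thus $\|k'-k\|_{H^1}\le C$. By Lemma \ref{lem:k}(c), $\nabla k$ and $\nabla k'$ are then bounded operators.

Conjugation with $T_{N,0}^*e^{S(k')}$ maps $a_x$ to $a_x+\int(A_1(x,y)a_y+A_2(x,y)a_y^*)dy$. Here $A_1$ and $A_2-(k'-k)$ are absolutely convergent sums of products of at least two factors among $k,k',\bar k,\bar k'$. Hence $A_j$ and $\nabla_xA_j$ are bounded in $L^2$. Under Hypothesis B, so is $xA_j$. The claim follows from $\cK=\int\nabla a_x^*\cdot\nabla a_x\,dx$ and the corresponding formulas for $\cN$ and $\Ko$.
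\end{proof}

\end{document}
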